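# Finite simple Lie pseudo-superalgebras over arbitrary enveloping algebras

Claude

*Autonomous unpublished manuscript*

**Abstract.** Bakalov, D'Andrea and Kac classified the finite simple Lie pseudoalgebras over $U(\mathfrak d)$ for $\dim\mathfrak d<\infty$. We remove the hypothesis on $\dim\mathfrak d$ and allow odd parts. For every Lie algebra $\mathfrak d$, finite simple Lie pseudo-superalgebras correspond bijectively to certain actions of finite-dimensional subalgebras of $\mathfrak d$ on simple linearly compact Lie superalgebras. We determine these actions for every superalgebra on Kac's list with at least two even variables. We also exhibit a simple linearly compact Lie superalgebra that is absent from that list.

## 1. Results

The field $k$ is algebraically closed of characteristic $0$. Let $\mathfrak d$ be a Lie algebra and $H=U(\mathfrak d)$. A *Lie pseudo-superalgebra*, called a *pseudoalgebra* below, is a $\mathbb Z/2$-graded left $H$-module $L$ with an even $H\otimes H$-linear map
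$$L\otimes L\to (H\otimes H)\otimes_HL,\qquad a\otimes b\mapsto[a*b],$$
satisfying the skew-symmetry and Jacobi identities of [BDK, §3] with Koszul signs. It is *finite* if it is finitely generated over $H$. It is *simple* if it is nonabelian and has no nonzero proper ideal. All subobjects are graded, and Koszul signs are not displayed. Derivations and isomorphisms of linearly compact algebras are continuous.

### Previously known results

* Bakalov, D'Andrea and Kac [BDK, §13.3] classified the finite simple $L$ when $L$ is purely even and $\dim\mathfrak d<\infty$.
* Fattori and Kac [FK] treated the super case with $\dim\mathfrak d=1$.
* For $1<\dim\mathfrak d<\infty$, Kac and Retakh [KR, Prop. 3.1] described the possible annihilation algebras in the super case. They noted that the classification had not been done. Individual examples with abelian $\mathfrak d$ appear in [CCK].

I know of no later classification in the super case, and of none for infinite-dimensional $\mathfrak d$.

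### New results

Consider triples $(\mathfrak e,\mathfrak s,\rho)$, where $\mathfrak e\subset\mathfrak d$ is a finite-dimensional subalgebra, $\mathfrak s$ is a simple linearly compact Lie superalgebra, and $\rho:\mathfrak e\to(\operatorname{Der}\mathfrak s)_{\bar0}$ is a homomorphism. The continuous dual $Q=\mathfrak s^*$ is a right module over $H'=U(\mathfrak e)$. Call the triple **admissible** if $Q$ is finitely generated and is not a torsion module. Two triples are *isomorphic* if they have the same $\mathfrak e$ and some isomorphism of the superalgebras intertwines the actions.

For an admissible triple, the bracket of $\mathfrak s$ makes $Q^\vee=\operatorname{Hom}_{H'}(Q,H')$ a pseudoalgebra (§2.3). Put
$$L(\mathfrak e,\mathfrak s,\rho)=H\otimes_{H'}[Q^\vee,Q^\vee].$$

**Theorem A.** *Let $\mathfrak d$ be any Lie algebra. Then $(\mathfrak e,\mathfrak s,\rho)\mapsto L(\mathfrak e,\mathfrak s,\rho)$ is a bijection from isomorphism classes of admissible triples to isomorphism classes of finite simple Lie pseudo-superalgebras over $U(\mathfrak d)$.*

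**Corollary B.** *The classification theorem of [BDK] holds for $\mathfrak d$ of any dimension. The purely even finite simple pseudoalgebras are the current pseudoalgebras over finite-dimensional simple Lie algebras and over $W(\mathfrak e)$, $S(\mathfrak e,\chi)$, $H(\mathfrak e,\chi,\omega)$, $K(\mathfrak e,\theta)$, where $\mathfrak e\subset\mathfrak d$ is finite-dimensional.*

To make Theorem A explicit we use Kac's list [K, CK1] of infinite-dimensional simple linearly compact Lie superalgebras. It has ten series and five exceptional members. We need one addition to it.

Write $\mathcal O=k[[x_1,\dots,x_m]]$, with maximal ideal $\mathfrak m$, derivation algebra $W_m$ and de Rham complex $\Omega$. For $m=2$, let $v=dx_1\wedge dx_2$ and let $\langle\,,\rangle$ be the determinant form on $k^2$. For $B\in GL_2(k)$ of trace $-1$, define $\mathfrak s_B$ to have even part $W_2$, odd part $\mathcal O\otimes k^2$, and brackets
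$$[X,u]=X(u)+(\operatorname{div}X)Bu,\qquad \iota_{[u,w]}v=\langle Bu,dw\rangle+\langle Bw,du\rangle .$$

**Proposition C.** *Each $\mathfrak s_B$ is a simple linearly compact Lie superalgebra. Diagonalizable $B$ give the algebras $SKO(2|3;\beta)$ with $\beta\ne0,-1$. If $B$ is a Jordan block, $\mathfrak s_B$ is not isomorphic to any algebra on Kac's list.*

For even $m\ge4$ we define an analogous simple algebra $SKO^\flat(m|m+1)$ in §3.1.

Below, $\chi$ and $\psi$ range over the characters of $\mathfrak e$. On $\bigwedge\mathfrak e^*$ put $d_\chi=d_{\rm CE}+\chi\wedge{}$, where $d_{\rm CE}$ is the Chevalley–Eilenberg differential. Let $\mathrm H^p_\chi$ be the cohomology of $d_\chi$.

**Theorem D.** *Let $\mathfrak s$ be one of the algebras below, with $m\ge2$ even variables. Admissible triples exist only if $\dim\mathfrak e=m$. For each such $\mathfrak e$, their isomorphism classes are parametrized bijectively as follows.*

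1. $W(m|n)$, $KO(m|m+1)$, $E(3|6)$, $E(4|4)$: there is exactly one class.
2. $HO(m|m)$ with $m\ge3$, and $E(5|10)$: a character of $\mathfrak e$.
3. $H(m|n)$: a character $\chi$ and a nondegenerate $\omega\in\bigwedge^2\mathfrak e^*$ with $d_\chi\omega=0$, where $\omega$ is taken up to a scalar.
4. $K(m|n)$: a contact form $\theta\in\mathfrak e^*$, up to a scalar.
5. $SHO(3|3)$: a character, and a homomorphism $\mathfrak e\to\mathfrak{sl}_2$ up to $SL_2$-conjugacy.
6. $\mathfrak s_B$: a homomorphism $\mathfrak e\to\operatorname{Lie}Z_B$ up to $Z_B$-conjugacy, where $Z_B$ is the centralizer of $B$ in $SL_2$.
7. $E(3|8)$: a point of a nonempty affine space over $\mathrm H^3(\mathfrak e,k)$.
8. $S(m|n)$: a character $\chi$ and, if $n\ge2$ is even, an element of $\mathrm H^m_\chi/k^\times$.
9. $SHO(m|m)$ and $SHO^\sim(m|m)$ with $m\ge4$, taken together: characters $\chi,\psi$ and an element
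$$(\kappa_j)\in\bigoplus_{2\le j\le m,\ j\text{ even}}\mathrm H^{m-j}_{\chi+j\psi}\quad\text{modulo}\quad(\kappa_j)\sim(\lambda^j\kappa_j),\ \lambda\in k^\times .$$
The algebra is $SHO^\sim$ exactly when $m$ is even and $\kappa_m\neq0$.
10. $SKO(m|m+1;\beta)$ with $m\ge3$. Put $c=m(1+\beta)/2$. Include $SKO^\sim$ in this case if $c=m+1$ is even, and $SKO^\flat$ if $c=m$ is even. The parameters are a character $\chi$ and, if $c$ is an even integer with $2\le c\le m+1$, an element
$$\kappa\in(\mathrm H_\chi^{m+1-c}\oplus \mathrm H_\chi^{m-c})/k^\times .$$
The algebra is $SKO^\sim$ or $SKO^\flat$ exactly when $\kappa$ has a nonzero component in $\mathrm H^0_\chi$.

This covers all of Kac's list with $m\ge2$, because of the isomorphisms
$$HO(2|2)\cong SKO(2|3;0)\cong S(2|1),\quad SHO^\sim(2|2)\cong H(2|1),\quad SKO(2|3;-1)\cong H(2|2)$$
(see [CK1] and [LS, §2.1]). The remaining cases are known. If $\dim\mathfrak s<\infty$, then $\mathfrak e=0$ and $L=H\otimes\mathfrak s$. If $m=1$, then $\dim\mathfrak e=1$ by Lemma 2, and [FK] applies.

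The moduli can be much larger than in the even case. For abelian $\mathfrak e$, case 9 contains a weighted projective space of dimension $2^{m-1}-2$ of pairwise nonisomorphic simple pseudoalgebras.

**Scope.** No proof below uses the completeness of Kac's list, and Theorem A uses no classification at all. I do not prove that the list becomes complete once $\mathfrak s_B$ and $SKO^\flat$ are added. The explicit enumeration is exhaustive provided that enlarged list is.

## 2. Proof of Theorem A

We use a dual form of the annihilation algebra method of [BDK]; compare [BL]. Lemmas 1 and 3 adapt ideas of Guillemin [G] and Blattner [B].

### 2.1. Coalgebras and growth

A *coalgebra* $(C,\delta)$ will mean the continuous dual of a linearly compact Lie superalgebra $\mathcal L=C^*$. Put $u\cdot c=(u\otimes1)\delta c$ for $u\in\mathcal L$. Up to sign this is the coadjoint action, and each space $\mathcal L\cdot c$ is finite-dimensional. Subcoalgebras are the same as submodules, and they are the annihilators of closed ideals. Call $C$ *simple* if $C^*$ is simple. In that case $\delta$ is injective and $C^*\cdot C=C$.

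If $U\subsetneq\mathcal L$ is an open subspace, then $\{u\in U:[u,\mathcal L]\subset U\}$ is a proper open subalgebra. Given any proper open subalgebra $\mathcal L_0$, put
$$V_0=\mathcal L_0^\perp,\qquad V_{p+1}=V_p+\mathcal L\cdot V_p,\qquad\mathcal L_p=V_p^\perp .$$
This is the usual filtration $\mathcal L_{p+1}=\{u\in\mathcal L_p:[u,\mathcal L]\subset\mathcal L_p\}$. The $\mathcal L_p$ are open ideals of $\mathcal L_0$, and their intersection is the largest ideal of $\mathcal L$ contained in $\mathcal L_0$. Iterated brackets embed $\mathcal L_p/\mathcal L_{p+1}$ in $S^{p+1}V_0\otimes V_0^*$. Hence $\dim V_p=O(p^{m_0})$, where $m_0=\dim(V_0)_{\bar0}$.

**Lemma 1.** *If $C\neq0$ and $\delta$ is injective, then $C$ has a simple subcoalgebra.*

*Proof.* The algebra $\mathcal L$ has no nonzero abelian quotient by a closed ideal. We must find a simple quotient. Take $\mathcal L_0$ maximal and put $I=\bigcap\mathcal L_p$.

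If $\mathcal L/I$ is not simple, choose a closed ideal $J$ with $I\subsetneq J\subsetneq\mathcal L$. Then $J+\mathcal L_0=\mathcal L$, so each $J+\mathcal L_p$ is an open ideal. It is proper for large $p$, since $0\ne J^\perp\subset\bigcup V_p$. Thus $\mathcal L$ has a nonzero finite-dimensional perfect quotient, and hence a simple one. ∎

An *$H$-coalgebra* is a coalgebra and a right $H$-module with $\delta(ch)=\delta(c)\Delta(h)$. Equivalently, $\mathfrak d$ acts on $C^*$ by even derivations, via $(au)(c)=u(ca)$. Then
$$u\cdot(ca)=(u\cdot c)a+(au)\cdot c\qquad(a\in\mathfrak d).\tag{1}$$

**Lemma 2.** *Let $\mathfrak e$ be any Lie algebra, $H'=U(\mathfrak e)$, and $Q$ a simple $H'$-coalgebra.*

(a) *If $Q$ is not torsion, then $\dim\mathfrak e\le m_0$.*

(b) *If $N=\dim\mathfrak e$ is finite and $Q$ is finitely generated, then $\dim V_p=O(p^N)$. If $Q$ is also torsion, then $\dim V_p=O(p^{N-1})$.*

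*Proof.* By simplicity, $Q=\bigcup V_p$.

(a) Take independent $a_1,\dots,a_N\in\mathfrak e$, and choose $r$ with $V_0a_i\subset V_r$ for all $i$. By (1) and induction, $V_pa_i\subset V_{p+r}$. Apply the ordered monomials of degree at most $p$ in the $a_i$ to a non-torsion element of some $V_s$. This gives $\binom{p+N}{N}\le\dim V_{s+rp}=O(p^{m_0})$, so $N\le m_0$.

(b) Let $F^p$ be the standard filtration of $H'$. Choose a finite-dimensional generating space $V\supset V_0$, and $r$ with $Q^*\cdot V\subset VF^r$. By (1), $Q^*\cdot(VF^p)\subset VF^{p+r}$. Hence $V_p\subset VF^{rp}$, which gives the first bound. If $qh=0$ with $h\neq0$, then $\dim qF^p\le\dim F^p-\dim F^{p-\deg h}$. This gives the second. ∎

### 2.2. Induction

Let $\mathfrak e\subset\mathfrak d$ be any subalgebra and $H'=U(\mathfrak e)$. Choose an ordered basis $\{\partial_i\}$ of a complement to $\mathfrak e$, and let $\partial^{(I)}$ be the ordered divided-power monomials in it. For an $H'$-coalgebra $Q$, the module
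$$\operatorname{Ind}Q=Q\otimes_{H'}H=\bigoplus_IQ\partial^{(I)}$$
is an $H$-coalgebra, with
$$\delta(q\partial^{(I)})=\sum_{I'+I''=I}\delta(q)\,(\partial^{(I')}\otimes\partial^{(I'')}).\tag{2}$$

**Lemma 3.** (a) *If $Q$ is simple, every nonzero subcoalgebra of $\operatorname{Ind}Q$ contains $Q$. In particular, $\operatorname{Ind}Q$ has no nonzero proper $H$-subcoalgebra.*

(b) *Let $Q$ be a simple subcoalgebra of an $H$-coalgebra $C$, and put $\mathfrak e=\{a\in\mathfrak d:Qa\subset Q\}$. Then the natural map $\operatorname{Ind}Q\to C$ is injective.*

*Proof.* (a) Given $c=\sum q_I\partial^{(I)}\ne0$, choose $I$ of maximal degree with $q_I\neq0$. Choose $u\in Q^*$ with $u\cdot q_I\ne0$. Regard $u$ as a functional on the summand $Q\partial^{(I)}$, extended by zero. By (2), this functional acts on $c$ to give $u\cdot q_I\in Q\setminus0$.

(b) First we show that every even module endomorphism $\gamma$ of $Q$ is scalar. Skew-symmetry gives $(1\otimes\gamma)\delta=\delta\gamma=(\gamma\otimes1)\delta$, so $\gamma(u\cdot q)=(u\circ\gamma)\cdot q$. Thus $\gamma$ preserves a nonzero finite-dimensional space $Q^*\cdot q$ and has an eigenvalue. The eigenspace is a submodule, hence is $Q$.

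It suffices to prove that $\mu:\bigoplus_{I\ne0}Q\partial^{(I)}\to C/Q$ is injective. By (1), each map $Q\to C/Q$, $q\mapsto q\partial_i$, is a $C^*$-module map. So the kernel of $\mu$ in degree one is a submodule of a direct sum of copies of $Q$. If it were nonzero, it would contain $\{\sum\lambda_iq\partial_i:q\in Q\}$ for some scalars $\lambda_i$, not all zero. Then $\sum\lambda_i\partial_i\in\mathfrak e$, a contradiction.

Now let $p\ge2$, and suppose $\mu$ is injective on the span of the terms of degree less than $p$. Suppose that $\sum_{1\le|I|\le p}q_I\partial^{(I)}$ maps into $Q$. Apply $\delta$ and project to $C/Q\otimes C/Q$. Only the terms of (2) with $I',I''\neq0$ survive, and $\mu\otimes\mu$ is injective on their span. Hence $\delta q_I=0$, and so $q_I=0$, whenever $|I|\ge2$. The degree one case finishes the proof. ∎

### 2.3. Duality

For a left or right $H$-module $M$, put $M^\vee=\operatorname{Hom}_H(M,H)$. Write $\bar h$ for the antipode of $h$. For a right module $C$, the map
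$$\Phi:C\otimes H\to C\otimes H,\qquad c\otimes h\mapsto c\,\overline{h_{(1)}}\otimes h_{(2)}$$
is bijective. It carries the diagonal action to the action on the second factor. In particular, $H^{\otimes n}$ is a free right $H$-module, and each pseudobracket can be written
$$[a*b]=\sum_i(h_i\otimes1)\otimes_He_i$$
for a unique tensor $\sum h_i\otimes e_i$. For submodules $N,N'$, let $[N,N']$ be the span of the $e_i$ that occur, with linearly independent $h_i$, for $a\in N$ and $b\in N'$. It is the smallest submodule $P$ with $[N*N']\subset H^{\otimes2}\otimes_HP$.

Suppose either that $L$ is a finite pseudoalgebra and $C=L^\vee$, or that $C$ is a finitely generated $H$-coalgebra and $L=C^\vee$. Write $a(c)\in H$ for the pairing. In each case the formula
$$(a\otimes b)(\delta c)=\sum_i(h_i\otimes1)\Delta(e_i(c))\tag{3}$$
defines the missing structure. Indeed, Hom from a finitely generated module commutes with direct sums, so in the two cases respectively
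$$\operatorname{Hom}_{H^{\otimes n}}(L^{\otimes n},H^{\otimes n})=(L^\vee)^{\otimes n},\qquad\operatorname{Hom}_H(C,H^{\otimes n})=H^{\otimes n}\otimes_HC^\vee .$$
For $n=2$ this gives the operation and its skew-symmetry. Iterating (3) identifies $[[a*b]*b']$ with $(\delta\otimes1)\delta$, and $[a*[b*b']]$ with $(1\otimes\delta)\delta$. So the case $n=3$ transfers the Jacobi identity.

For $b\in L$ put $T_b=\Phi(1\otimes b)\delta:C\to C\otimes H$. Then $T_b(ch)=T_b(c)(1\otimes h)$, and (3) becomes
$$(a\otimes1)T_b(c)=\sum_ih_i\otimes e_i(c).\tag{4}$$
Call a submodule $N\subset C^\vee$ *faithful* if its annihilator $N^\perp\subset C$ is zero.

**Lemma 4.** *Let $(\mathfrak e,\mathfrak s,\rho)$ be admissible, $Q=\mathfrak s^*$, $C=\operatorname{Ind}Q$ and $M=C^\vee$. Then $[M,M]=L(\mathfrak e,\mathfrak s,\rho)$. This pseudoalgebra is finite, simple and faithful, and it is the only faithful simple subalgebra of $M$.*

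*Proof.* Since $Q$ is finitely generated and $H$ is free over $H'$, we have $M=\operatorname{Hom}_{H'}(Q,H)=H\otimes_{H'}Q^\vee$, compatibly with brackets. Hence $[M,M]=L(\mathfrak e,\mathfrak s,\rho)$. The ring $H'$ is a Noetherian domain, so all submodules of $Q^\vee$ are finitely generated. Also $Q^\vee\ne0$, because $Q$ modulo torsion embeds in a free module [BDK, §2.1].

For $u\in C^*$ and $b\in M$, put $u\cdot b=(u\otimes1)T_b\in M$. We make two observations.

(i) *If $N$ is faithful, then $[N,N']=C^*\cdot N'$ for every submodule $N'$.* By (4), $[N,N']$ is spanned by the elements $(x\circ a)\cdot b$ with $x\in H^*$, $a\in N$, $b\in N'$. Since $C$ is finitely generated, $T_b(C)\subset E\otimes H$ for some finite-dimensional $E$. By faithfulness, the restrictions of the functionals $x\circ a$ span $E^*$.

(ii) *If $N\ne0$ and $C^*\cdot N\subset N$, then $N$ is faithful.* For $c\in N^\perp$ and $b\in N$ we have $T_b(c)=0$. Thus $\delta c\in C\otimes N^\perp$, and $N^\perp$ is a proper $H$-subcoalgebra. It vanishes by Lemma 3(a).

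By (ii), $M$ is faithful. By (i), its ideals are the $C^*$-stable submodules. So each nonzero ideal $N$ is faithful and contains $[N,M]=C^*\cdot M=[M,M]$.

Since $\delta\neq0$, every faithful subalgebra is nonabelian. In particular, $[M,M]$ is a nonzero ideal, and so it is faithful. By (i), every ideal of a faithful subalgebra is an ideal of $M$. This proves that $[M,M]$ is simple. It also shows that a faithful simple subalgebra $L$ satisfies $L\supset[M,M]\supset[L,L]=L$. ∎

### 2.4. The triple of a simple pseudoalgebra

Let $L$ be finite and simple. Fix a homogeneous $k$-basis $\{e_i\}$ of $L$ and write
$$[a*b]=\sum_i(\phi_i^b(a)\otimes1)\otimes_He_i .$$
The $\phi^b_i$ belong to $L^\vee$, and they are not all zero. For fixed $b$ only finitely many are nonzero, because $L$ is finite. By (4),
$$T_b(c)=\sum_i\phi^b_i\otimes e_i(c)\qquad(c\in L^\vee).\tag{5}$$

**Step 1: $L^\vee$ has exactly one simple subcoalgebra.** Since $L=[L,L]$, the cobracket of $L^\vee$ is injective. Lemma 1 gives existence.

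Let $C\ne0$ be an $H$-subcoalgebra of $L^\vee$. By (4), the kernel of $L\to C^\vee$ is a proper ideal, so it is zero. Thus the maps $e_i|_C$ are linearly independent. Since $T_b(C)\subset C\otimes H$, formula (5) shows that $C$ contains every $\phi_i^b$. Any two nonzero $H$-subcoalgebras therefore meet nontrivially.

If $Q_1,Q_2$ are simple subcoalgebras, then $Q_iH\cong\operatorname{Ind}Q_i$ by Lemma 3(b). Lemma 3(a) now gives $Q_1H=Q_2H$, and then $Q_1=Q_2$.

Let $Q$ be this simple subcoalgebra and $\mathfrak e$ its stabilizer in $\mathfrak d$. Put $H'=U(\mathfrak e)$ and $C=QH\cong\operatorname{Ind}Q$.

**Step 2: $Q$ embeds in a free $H'$-module of finite rank.** We have $H=\bigoplus_I\overline{\partial^{(I)}}H'$. For $b\in L$ and $q\in Q$, write
$$b(q)=\sum_I\overline{\partial^{(I)}}\,b_I(q),\qquad b_I\in\operatorname{Hom}_{H'}(Q,H').$$
For $h\in H'$,
$$\Phi\bigl(q\otimes\overline{\partial^{(I)}}h\bigr)=\sum_{I'+I''=I}q\,\overline{h_{(1)}}\,\partial^{(I')}\otimes\overline{\partial^{(I'')}}\,h_{(2)} .$$
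Hence the component of $T_b(q)$ in $Q\partial^{(I)}\otimes H'$ is $\bigl(\Phi(1\otimes b_I)\delta q\bigr)(\partial^{(I)}\otimes1)$.

By (5), this component vanishes for $I$ outside a finite set that does not depend on $q$. For such $I$ we get $(1\otimes b_I)\delta=0$. So $b_I$ kills $Q^*\cdot Q=Q$.

As $b$ runs through a finite generating set of $L$, the finitely many nonzero $b_I$ have no common kernel on $Q$. They give the embedding.

**Step 3: conclusion.** By Step 2 and Lemma 2(a), $\dim\mathfrak e<\infty$. So $H'$ is Noetherian, and $Q$ is finitely generated and torsion-free. Thus $\mathfrak e$, $\mathfrak s=Q^*$ and the action $\rho$ form an admissible triple. By (3) and Step 1, $L$ is a faithful simple subalgebra of $C^\vee$. Lemma 4 gives $L\cong L(\mathfrak e,\mathfrak s,\rho)$.

Conversely, start with an admissible triple and put $L=L(\mathfrak e,\mathfrak s,\rho)$. By Lemma 4, $L$ is finite and simple, and $\operatorname{Ind}\mathfrak s^*$ embeds in $L^\vee$ as an $H$-coalgebra. So $\mathfrak s^*$ is the unique simple subcoalgebra of $L^\vee$, and its stabilizer is $\mathfrak e$. The two constructions are mutually inverse, which proves Theorem A. ∎

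In particular, the finite simple $H$-pseudoalgebras are exactly the currents over finite simple $U(\mathfrak e)$-pseudoalgebras with $\dim\mathfrak e<\infty$. Corollary B follows by applying [BDK, §13.3] to $\mathfrak e$. ∎

## 3. The superalgebras

### 3.1. The series

Let $\Lambda$ be $\mathcal O$ with finitely many odd variables $\xi_i$ adjoined. There are five *ambient* algebras $\mathfrak a\subset\operatorname{Der}\Lambda$. The algebra $W$ consists of all vector fields. The algebras $H$ and $HO$ preserve a symplectic form $\omega$. The algebras $K$ and $KO$ preserve a contact distribution.

Let $A$ be the group of automorphisms of $\Lambda$ preserving, respectively, nothing, the line $k\omega$, or the distribution. Let $\hat{\mathfrak a}$ be the Lie algebra of even vector fields preserving the same structure. It equals $\mathfrak a_{\bar0}$, except that one adjoins the Euler field for $H$, and $\varepsilon=\sum\xi_i\,\partial/\partial\xi_i$ for $HO$.

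The algebras $W$, $HO$, $KO$ are graded by the eigenvalues $j\ge-1$ of $\operatorname{ad}\varepsilon$. Put $\mathfrak n=\mathfrak a_2\oplus\mathfrak a_4\oplus\cdots$. Each of the three acts, by operators $\mathsf L_f$, on a free $\Lambda$-module $\mathcal F=\bigoplus_{j\ge0}\mathcal F_j$ of rank one.

* **Type $W$.** Here $\mathcal F_j=\Omega^m\otimes\bigwedge^j(\xi)$, the Berezinian densities. Call every element *closed*. Call an element of positive degree *exact* if its coefficient of $\xi_1\cdots\xi_n$ lies in $d\Omega^{m-1}$.
* **Type $HO$.** Put $\xi_i=\partial_i=\partial/\partial x_i$. Then $\mathfrak a_j=\mathcal O\otimes\bigwedge^{j+1}(\partial_1,\dots,\partial_m)$ with the Schouten bracket, modulo constants when $j=-1$. Put $\mathcal F_j=\Omega^{m-j}$, and let $\varepsilon$ act on it by $j$.
* **Type $KO$.** Adjoin a variable $x_0$ and put $\xi_i=e^{-x_0}\partial_i$ for $0\le i\le m$. Then $\mathfrak a_j=e^{-jx_0}\mathcal O\otimes\bigwedge^{j+1}(\partial_0,\dots,\partial_m)$ with the Schouten bracket. Fix $c\in k$. Put $\tilde\Omega=\Omega\oplus dx_0\wedge\Omega$ and $\mathcal F_j=e^{(c-j)x_0}\tilde\Omega^{m+1-j}$.

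In the last two types, $\Lambda$ acts by contraction and $\mathsf L_f=[d,\iota_f]$, so that $[\mathsf L_f,\iota_g]=\pm\iota_{[f,g]}$. The words *closed* and *exact* refer to the complexes $\Omega$ and $e^{wx_0}\tilde\Omega$. This is the identification of semidensities with differential forms [Kh].

The ambient structure is homogeneous for $\varepsilon$. Taking degree zero parts therefore gives $A=A_0\ltimes\exp\mathfrak n$, where $A_0$ is as follows.

* For $W$, it is $\operatorname{Aut}\mathcal O\ltimes GL_n(\mathcal O)$.
* For $HO$, it is generated by $\operatorname{Aut}\mathcal O$ and the scalings $\lambda^\varepsilon$. Indeed, a degree zero automorphism fixing $x$ and $\omega$ fixes $\sum\xi_idx_i$, so it is trivial.
* For $KO$, one also needs the substitutions $x_0\mapsto x_0+f$ with $f\in\mathfrak m$. Indeed, a degree zero contact transformation fixing $x$ multiplies $\xi_0$ by a unit, and that unit determines it.

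Thus $A$ acts on $\mathcal F$ compatibly with $\mathsf L$, with $\lambda^\varepsilon$ acting on $\mathcal F_j$ by $\lambda^j$ in the last two types.

A **density** is a closed element $\sigma=\sigma_0+\sigma_2+\sigma_4+\cdots$ of $\mathcal F$ such that $\sigma_0$ does not vanish at the origin. Let $\mathfrak s_\sigma$ be the closed derived algebra of $\{f\in\mathfrak a:\mathsf L_f\sigma=0\}$.

**Lemma 5** (Moser's argument). *Two densities with the same $\sigma_0$ are conjugate under $\exp\mathfrak n$ if and only if their difference is exact.*

*Proof.* We use two facts.

(i) If $f\in\mathfrak n$ and $\alpha$ is closed, then $\mathsf L_f\alpha$ is exact.

(ii) For even $j\ge2$, every exact element of $\mathcal F_j$ equals $\mathsf L_f\sigma_0$ for some $f\in\mathfrak a_j$.

For $HO$ and $KO$, we have $\mathsf L_f\alpha=d\iota_f\alpha$. Moreover, $f\mapsto\iota_f\sigma_0$ maps $\mathfrak a_j$ bijectively onto the term preceding $\mathcal F_j$ in its complex. This proves both facts.

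For $W$, fact (i) holds because a $\xi$-derivative has no top coefficient. For (ii) with $j<n$, use the fields $p(x)\xi_l\xi^I\,\partial/\partial\xi_l$ with $l\notin I$. For $j=n$, use $\xi_1\cdots\xi_nY$ with $Y\in W_m$.

Necessity follows from (i). For sufficiency, use (ii) to remove the lowest term of the difference, and repeat. ∎

Let $\nu=dx_1\cdots dx_m$ in types $W$ and $HO$, and $\nu=e^{cx_0}dx_0\cdots dx_m$ in type $KO$. A change of the variables $x$ makes $\sigma_0=\nu$. The complex $e^{wx_0}\tilde\Omega$ is acyclic for $w\neq0$, because $[d,\iota_{\partial_0}]=w$ on it. By Lemma 5, the Poincaré lemma and scaling, every density is $A$-conjugate to one of the following.

* $\nu$. This gives $S(m|n)$, $SHO(m|m)$, and $SKO(m|m+1;\beta)$ with $c=m(1+\beta)/2$.
* $\nu+1$, in type $HO$ with $m$ even or in type $KO$ with $c=m+1$ even. This gives $SHO^\sim$ and $SKO^\sim$, since $\nu+1=(1\pm\prod_i\xi_i)\nu$; compare [CK2, Examples 3.1, 3.2].
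* $\nu+dx_0$, in type $KO$ with $c=m$ even. For $m\ge4$ we call the resulting algebra $SKO^\flat(m|m+1)$.

To check the value of $c$, write $f=e^{x_0}G$ with $G\in\Lambda$. The equation $\mathsf L_f\nu=0$ reads
$$\sum_{i\ge1}\partial_{x_i}\partial_{\xi_i}G+\Bigl(c-\sum_{i\ge1}\xi_i\partial_{\xi_i}\Bigr)\partial_{\xi_0}G=0 .$$
Substitute $\tau=\sum x_i\xi_i-2\xi_0$, and let $E$ be the Euler operator in the variables $x_i,\xi_i$ with $i\ge1$. The equation becomes $\bigl(\sum\partial_{x_i}\partial_{\xi_i}+(E-m\beta)\partial_\tau\bigr)G=0$, which is the usual defining equation.

**Lemma 6.** *The algebra $SKO^\flat(m|m+1)$ is simple. Its completed associated graded algebra for the principal filtration is $SKO(m|m+1;1)$.*

*Proof.* Take $c=m$, and for any density put $\mathfrak t_\sigma=\{f:\iota_f\sigma\text{ is exact}\}$. This space lies in the stabilizer of $\sigma$. It contains $\mathfrak s_\sigma$, because $\iota_{[f,g]}\sigma=\pm d\iota_f\iota_g\sigma$ for $f,g$ in the stabilizer. Hence it is a subalgebra.

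The algebra $\mathfrak s_\nu$ has codimension one in the stabilizer of $\nu$ ([K]; [LS, §2.1]). The form $1$ is closed but not exact, so $\mathfrak t_\nu=\mathfrak s_\nu$.

Now let $\sigma=\nu+dx_0=F\nu$, where $F=1\pm\xi_1\cdots\xi_m$. Then $\mathfrak t_\sigma=F^{-1}\mathfrak s_\nu$, so its completed associated graded algebra is the simple algebra $\mathfrak s_\nu$. Therefore $\mathfrak t_\sigma$ is simple, and so it equals $\mathfrak s_\sigma$. ∎

### 3.2. Proof of Proposition C

The odd part of $\mathfrak s_B$ is a $W_2$-module, because divergence is a cocycle. Put $\alpha(u,w)=\langle Bu,dw\rangle+\langle Bw,du\rangle$. The identity $\langle By,z\rangle+\langle y,Bz\rangle=-\langle y,z\rangle$ gives
$$\alpha([X,u],w)+\alpha(u,[X,w])=(\mathsf L_X-\operatorname{div}X)\,\alpha(u,w)=\iota_{[X,[u,w]]}v .$$

The remaining Jacobi identity is $[[u,u],u]=0$. Put $Y=\frac12[u,u]$ and $du_1\wedge du_2=Jv$. From $\iota_Yv=(Bu)_1du_2-(Bu)_2du_1$ we get
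$$Y(u)=J\,Bu,\qquad\operatorname{div}Y=(\operatorname{tr}B)J=-J .$$
Hence $[Y,u]=0$.

For simplicity, note that $\alpha(u,x_1w)-x_1\alpha(u,w)=\langle Bu,w\rangle dx_1$. So every nonzero closed ideal meets $W_2$, and therefore contains it. It then contains $[\partial_1,\mathcal O\otimes k^2]=\mathcal O\otimes k^2$.

Let $c=1+\beta\ne0,1$. In the model of §3.1, $SKO(2|3;\beta)$ is spanned by three kinds of elements:

* $X-c^{-1}(\operatorname{div}X)\partial_0$, with $X\in W_2$;
* $e^{x_0}f$, with $f\in\mathcal O$;
* the bivectors $P_g$ with $\iota_{P_g}\nu=d(e^{(c-1)x_0}g)$, with $g\in\mathcal O$.

The field $X$ acts on $(f,g)$ as in $\mathfrak s_B$ with $B=\operatorname{diag}(-1/c,\,(1-c)/c)$. The contraction of $[e^{x_0}f,P_g]$ with $\nu$ is $\pm d(e^{x_0}f)\wedge d(e^{(c-1)x_0}g)$. Its $dx_0$-coefficient is $\pm e^{cx_0}(f\,dg-(c-1)g\,df)$. After rescaling $g$, this is the bracket of $\mathfrak s_B$.

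For every $B$,
$$\operatorname{End}_{W_2}(\mathcal O\otimes k^2)=\{T\in\mathfrak{gl}_2:TB=BT\}.\tag{6}$$
Indeed, a continuous endomorphism commutes with $\mathfrak{sl}_2\subset W_2$, so it acts by a matrix in each polynomial degree. It commutes with the $\partial_i$, so these matrices coincide. The Euler field then gives $TB=BT$. For a Jordan block the ring (6) is local, so the odd part is indecomposable.

The even part of each algebra on Kac's list maps onto one of $W_m,S_m,H_m,K_m$. It can be isomorphic to $W_2$ only if $m=2$ and this map is an isomorphism onto $W_2$. Among the algebras with nonzero odd part, this excludes $W(2|n)$, $H(2|n)$, $KO(2|3)$, and $S(2|n)$ with $n\ge2$. Up to the isomorphisms in §1, only $SKO(2|3;\beta)$ with $\beta\neq-1$ remains. Its odd part is the direct sum of its components of $\varepsilon$-degrees $-1$ and $1$, so it is decomposable. ∎

### 3.3. Derivations and automorphisms

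Outside cases 5 and 6 of Theorem D, let $\mathfrak s_0$ be the principal subalgebra of $\mathfrak s$. For the series, it consists of the fields vanishing at the origin. We quote the following facts; see [CK2, §1] for the passage from $\mathbb C$ to $k$.

**(F1)** For Kac's algebras in Theorem D outside cases 5 and 6, $\mathfrak s_0$ is invariant under all automorphisms [CK2, Thm. 3.4]. For the series, the degree $-1$ part of the principal filtration is an irreducible $\mathfrak s_0$-module [CK2, §§1, 3].

**(F2)** For Kac's algebras in case 9, and in case 10 with $c\in\{m,m+1\}$, $\mathfrak s_0$ is the unique proper open subalgebra of minimal codimension ([CK1, Introduction and §11]; [CK2, Remark 4.1]).

**(F3)** The even parts of $E(4|4)$, $E(5|10)$ and $E(3|6)$ are $W_4$, $S_5$ and $W_3\ltimes(\mathcal O\otimes\mathfrak{sl}_2)$. The even part of $E(3|8)$ is $W_3\oplus(\mathcal O\otimes\mathfrak{sl}_2)\oplus d\Omega^1$. There $d\Omega^1$ is an abelian ideal with the natural $W_3$-action, the quotient is $W_3\ltimes(\mathcal O\otimes\mathfrak{sl}_2)$, and the constant $\mathfrak{sl}_2$ commutes with $W_3\oplus d\Omega^1$. All derivations of these four algebras are inner, up to the grading derivation of $E(5|10)$ [CK1, in particular Prop. 1.8 and §10].

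**(F4)** Every automorphism of $E(3|8)$ has the form $g_0\exp\operatorname{ad}u$, where $u$ is even of positive principal degree and $g_0\in k^\times\cdot(SL_3\times SL_2)$. This group acts faithfully on the degree $-1$ part $k^3\otimes k^2$ [CK2, Props. 1.2(b), 2.1].

Fact (F2) also holds for $SKO^\flat$. Indeed, passing to associated graded algebras preserves codimension, so Lemma 6 applies.

Put $\mathfrak g=(\operatorname{Der}\mathfrak s)_{\bar0}$. If $D\in\mathfrak g$ is locally finite on $\mathfrak s^*$, its Jordan components $D_s,D_n$ are derivations. They give automorphisms
$$\exp(tD_n)\ \ (t\in k),\qquad\gamma(D_s)\ \ \bigl(\gamma\in\operatorname{Hom}((k,+),k^\times)\bigr).\tag{7}$$
The homomorphisms $\gamma$ separate the points of $k$. Hence $D$ preserves every closed subspace invariant under $\operatorname{Aut}\mathfrak s$.

**Lemma 7.** *Consider the series outside cases 5 and 6.*

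(a) *If $\mathfrak s=\mathfrak a$, then $\operatorname{Aut}\mathfrak s=A$ and $\mathfrak g=\hat{\mathfrak a}$.*

(b) *For fixed $\mathfrak a$ and $c$, the isomorphisms $\mathfrak s_\sigma\to\mathfrak s_{\sigma'}$ are given by the $g\in A$ with $g\sigma\in k\sigma'$. For $\mathfrak s=\mathfrak s_\sigma$ we have $\mathfrak g=\{D\in\hat{\mathfrak a}:D\sigma\in k\sigma\}$.*

*Proof.* Isomorphisms preserve principal subalgebras by (F1) and (F2).

Next we show that each $D\in\mathfrak g$ is locally finite modulo inner derivations. Outside type $K$, the algebra $\mathfrak s$ in its standard form contains $\mathfrak r=\mathfrak{sl}_m$ or $\mathfrak{sp}_m$, acting linearly. The $\mathfrak r$-module $\mathfrak s^*$ is a quotient of $S(k^m)\otimes E$ with $\dim E<\infty$. So its isotypic components are finite-dimensional. By Whitehead's lemma we may subtract an inner derivation so that $D(\mathfrak r)=0$. Then $D$ preserves these components.

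In type $K$, subtract an inner derivation so that $D$ maps the grading element into degree zero. Then $D$ preserves the principal grading, whose components are finite-dimensional.

So, modulo inner derivations, $D$ preserves all closed $\operatorname{Aut}\mathfrak s$-invariant subspaces, including $\mathfrak s_0$. The realization theorem [GS, B] identifies $\Lambda$ canonically with $\operatorname{Hom}_{U(\mathfrak s_0)}(U(\mathfrak s),k)$. Hence isomorphisms and even derivations are induced by automorphisms and vector fields of $\Lambda$.

By transitivity, an $\mathfrak s$-invariant tensor or distribution is determined by its value at the origin. By (F1) and Schur's lemma, $\omega$ is the only invariant 2-form of its parity, up to a scalar. In the contact types, the contact hyperplane is irreducible of dimension greater than one, so it is the only invariant hyperplane. Our maps therefore lie in $A$ and $\hat{\mathfrak a}$.

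Finally, if $G\sigma$ with $G\in\Lambda$ is killed by $\mathfrak s_\sigma$, then $G$ is killed by a transitive algebra and is constant. So $\mathfrak s_\sigma$ determines $k\sigma$. The converse inclusions are clear. ∎

For $SHO^\sim$, the lemma gives the outer derivation $\sum x_i\,\partial/\partial x_i$, which is not listed in [CK1, Prop. 1.8(a)]. We use that proposition only for the exceptional algebras.

For $\mathfrak s_B$, an endomorphism $T$ in (6) multiplies the odd bracket by $\det T$. Since $\operatorname{Der}W_2=W_2$, we get $\mathfrak g=W_2\oplus\operatorname{Lie}Z_B$. The automorphisms trivial on the even part form $Z_B$. Take $\mathfrak s_0=\mathfrak mW_2\oplus(\mathfrak m\otimes k^2)$.

For $SHO(3|3)$, the model of §3.1 gives even part $S_3$ and odd part $(\mathcal O/k)\otimes k^2$. The odd bracket is
$$\iota_{[f\otimes y,\,g\otimes z]}\nu=\langle y,z\rangle\,df\wedge dg .$$
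As in (6), the endomorphisms of the odd part are the constant matrices. We have $\operatorname{Der}S_3=CS_3=kE\ltimes S_3$, and the Euler field $E$ extends to the odd part as $E-\frac32$. Thus $\mathfrak g=CS_3\oplus\mathfrak{sl}_2$. The automorphisms trivial on the even part form $SL_2$. Take $\mathfrak s_0=(S_3\cap\mathfrak mW_3)\oplus(\mathfrak m^2\otimes k^2)$.

In every case we now have a homomorphism $\pi:\mathfrak g\to W_m$. For the series it is restriction to $\xi=0$. Put $\mathfrak g_0=\pi^{-1}(\mathfrak mW_m)$. The descriptions above show the following.

* The image $\pi(\mathfrak s_{\bar0})$ is one of $W_m,S_m,H_m,K_m$.
* The algebra $\mathfrak g_0$ preserves $\mathfrak s_0$, and $\mathfrak g_0\cap\mathfrak s=(\mathfrak s_0)_{\bar0}$.
* The group $\operatorname{Aut}\mathfrak s$ preserves $(\mathfrak s_0)_{\bar0}$. In cases 5 and 6, this is (F1) for $S_3$ and $W_2$. By the realization theorem, $\operatorname{Aut}\mathfrak s$ acts on $\mathcal O$, and $\pi$ is equivariant.

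## 4. Proof of Theorem D

### 4.1. Admissibility

Call $\rho:\mathfrak e\to\mathfrak g$ *simply transitive* if $a\mapsto\pi\rho(a)|_{x=0}$ is a bijection $\mathfrak e\to k^m$.

**Lemma 8.** *The triple is admissible if and only if $\rho$ is simply transitive.*

*Proof.* Form the spaces $V_p\subset Q=\mathfrak s^*$ from $\mathfrak s_0$. The even part of $V_p^*$ maps onto the $p$-jets of $\pi(\mathfrak s_{\bar0})$. So $\dim V_p$ is at least a positive multiple of $p^m$.

Suppose the triple is admissible. Lemma 2(b) gives $\dim\mathfrak e\ge m$. By Lemma 4, $Q^\vee$ is faithful, so $Q$ is torsion-free. Since $\mathfrak g_0$ preserves the finite-dimensional space $V_0$, it follows that $\rho^{-1}(\mathfrak g_0)=0$. Thus $\rho$ is simply transitive.

Conversely, suppose $\rho$ is simply transitive. The space $V_0$ generates $Q$ under $\mathfrak g\oplus\mathfrak s_{\bar1}$, and it is stable under the subalgebra $\mathfrak g_0\oplus(\mathfrak s_0)_{\bar1}$. A complement to this subalgebra is the sum of $\rho(\mathfrak e)$ and a finite-dimensional odd space. By the PBW theorem, $Q$ is finitely generated over $U(\mathfrak e)$. By Lemma 2(b), it is not torsion. ∎

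It remains to classify simply transitive homomorphisms modulo $\operatorname{Aut}\mathfrak s$.

We use the formal Frobenius theorem in the following form. For a finite-dimensional Lie algebra $\mathfrak f$, every flat $\mathfrak f$-valued connection form over $\mathcal O$ is removed by a gauge transformation in $\exp(\mathfrak m\otimes\mathfrak f)$. In particular, a finite free $\mathcal O$-module with a flat connection has a horizontal basis.

The fields $\bar\rho(a)=\pi\rho(a)$ form a frame. So any $\mathfrak e$-action on such a module that satisfies the Leibniz rule is a flat connection. For example, put
$$\Omega_\chi=\{\alpha\in\Omega:\mathsf L_{\bar\rho(a)}\alpha=-\chi(a)\alpha\text{ for all }a\in\mathfrak e\}.$$
Evaluation at the origin identifies $\Omega_\chi$ with $\bigwedge\mathfrak e^*$. It carries $d$ to $-d_\chi$, as one checks on functions and on invariant 1-forms. Thus $\Omega_\chi$ has cohomology $\mathrm H_\chi$.

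### 4.2. Cases 1–7: the action on $\mathcal O$

The algebra $\bar{\mathfrak g}=\pi(\mathfrak g)$ is the stabilizer of a structure on $\mathcal O$:

* a line of volume forms, for $E(5|10)$ and $SHO(3|3)$;
* a line of symplectic forms, in case 3;
* a contact distribution, in case 4;
* no structure otherwise, so that $\bar{\mathfrak g}=W_m$.

Let $\bar G\subset\operatorname{Aut}\mathcal O$ be the stabilizer of this structure. It is the normalizer of $\bar{\mathfrak g}$, and it is an extension of $GL_m$ or a conformal symplectic group by a prounipotent group. So it is generated by the grading torus and the exponentials of topologically nilpotent elements of $\bar{\mathfrak g}$.

Lift these elements, and the grading field, to $\mathfrak g_0$. The lifts preserve each $V_p$, so they are locally finite. Formula (7) now shows that $\operatorname{Aut}\mathfrak s\to\bar G$ is onto. Let $G^1$ be its kernel.

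By the realization theorem, any two simply transitive actions of $\mathfrak e$ on $\mathcal O$ are conjugate by a unique automorphism. By the formal Darboux theorems, all structures of a given type are equivalent [BDK, §6]. Hence the $\bar G$-classes of simply transitive maps $\bar\rho:\mathfrak e\to\bar{\mathfrak g}$ correspond to the structures invariant under one fixed simply transitive action. By §4.1 these are, respectively:

* a character $\chi$;
* a pair $(\chi,k^\times\omega)$ with $\omega$ nondegenerate and $d_\chi\omega=0$;
* a contact form up to a scalar, since an invariant line bundle in $\Omega^1$ has a horizontal generator;
* a single class.

The stabilizer of $\bar\rho$ in $\bar G$ is trivial. It therefore remains to classify the lifts $\rho$ of a fixed $\bar\rho$ modulo $G^1$.

### 4.3. Cases 1–7: the lifts

For $E(4|4)$ and $E(5|10)$, the map $\pi$ is injective, so the lift is unique. In cases 5 and 6, §3.3 shows that a lift is a homomorphism to $\mathfrak{sl}_2$ or $\operatorname{Lie}Z_B$, and that $G^1$ is $SL_2$ or $Z_B$. This settles those cases.

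For the others we use a **gauge step**. Let $\mathfrak k'\subset\mathfrak k\subset\ker\pi$ be closed ideals of $\mathfrak g$, and let $\rho_0:\mathfrak e\to\mathfrak g/\mathfrak k'$ be a homomorphism lifting $\bar\rho$. Assume that:

* $\mathfrak k/\mathfrak k'\cong\mathcal O\otimes\mathfrak f$, with $\rho_0(a)$ acting as $\bar\rho(a)\otimes1$;
* elements of $\mathfrak m\otimes\mathfrak f$ lift to elements of $\mathfrak k$ of positive principal degree.

If $\rho\equiv\rho_0\pmod{\mathfrak k}$, then $\rho-\rho_0$ is a flat $\mathfrak f$-valued connection form. The gauge transformation removing it lifts to an automorphism $\exp\operatorname{ad}u\in G^1$. So $\rho$ is conjugate to a map congruent to $\rho_0$ modulo $\mathfrak k'$.

An abelian layer $\mathfrak k/\mathfrak k'$ satisfies the first assumption whenever it is a finite free $\mathcal O$-module with a Leibniz action. One chooses a horizontal basis.

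For $W$, $H$, $K$, $KO$ and $E(3|6)$, the map $\pi$ has its standard splitting. We take $\rho_0=\bar\rho$ through that splitting. The kernel of $\pi$ has a finite filtration by ideals, with the following layers.

| Type | First layer | Further layers, all abelian |
|---|---|---|
| $W$ | $\mathcal O\otimes\mathfrak{gl}_n$ | $\mathfrak a_2,\mathfrak a_4,\dots$ |
| $H$, $K$ | $\mathcal O\otimes\mathfrak{so}_n$ | $\mathcal O\otimes\bigwedge^4k^n,\ \mathcal O\otimes\bigwedge^6k^n,\dots$ |
| $KO$ | $\mathcal O\partial_0$ | $\mathfrak a_2,\mathfrak a_4,\dots$ |
| $E(3\vert 6)$ | $\mathcal O\otimes\mathfrak{sl}_2$ | none |

For $H$ and $K$, the filtration is by the order of the Hamiltonian in $\xi$. Both assumptions hold for each layer. Successive gauge steps therefore conjugate $\rho$ to $\rho_0$.

For $HO$ we have $\mathfrak g=(W_m\oplus k\varepsilon)\ltimes\mathfrak n$. Modulo $\mathfrak n$, a lift equals $\rho_\psi=\bar\rho+\psi\varepsilon$ for a character $\psi$. This character is an invariant, since $\rho(a)\omega=\psi(a)\omega$. Gauge steps on $\mathfrak a_2,\mathfrak a_4,\dots$ conjugate $\rho$ to $\rho_\psi$. This completes cases 1–4.

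For $E(3|8)$, put $Z=d\Omega^1$. One gauge step gives $\rho\equiv\bar\rho\pmod Z$. The obstruction to the existence of such a lift lies in $\mathrm H^2(\mathfrak e,Z)$. When it vanishes, these lifts modulo $\exp\operatorname{ad}Z$ form an affine space over $\mathrm H^1(\mathfrak e,Z)$.

Each $\Omega^p$ is a finite sum of copies of the coinduced module $\mathcal O\cong U(\mathfrak e)^*$, so it has no higher $\mathfrak e$-cohomology. The exact sequence $0\to Z\to\Omega^2\to\Omega^3\to0$ gives
$$\mathrm H^2(\mathfrak e,Z)=0,\qquad \mathrm H^1(\mathfrak e,Z)=(\Omega^3)^{\mathfrak e}/d(\Omega^2)^{\mathfrak e}=\mathrm H^3(\mathfrak e,k).$$

We check that there are no further identifications. Suppose $g\in G^1$ carries one such lift to another, and write $g=g_0\exp\operatorname{ad}u$ as in (F4). Since $g$ acts trivially on $\mathcal O$, we have $g_0\in SL_2$ and $u=u'+z$, with $u'\in\mathfrak m\otimes\mathfrak{sl}_2$ and $z\in Z$. By (F3), $g_0$ fixes both lifts. Modulo $Z$, the element $u'$ therefore commutes with $\bar\rho(\mathfrak e)$. So it is constant, and hence zero. This proves case 7.

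### 4.4. Cases 8–10

By Lemmas 7 and 8, we must classify pairs $(\rho,k\sigma)$ modulo $A$. Here $\rho:\mathfrak e\to\hat{\mathfrak a}$ is simply transitive and preserves the line spanned by the density $\sigma$.

Fix a simply transitive $\bar\rho:\mathfrak e\to W_m$. By cases 1 and 2 for the ambient algebra, we may assume $\rho=\bar\rho+\psi\varepsilon$. In type $HO$ the character $\psi$ is uniquely determined. In types $W$ and $KO$ we take $\psi=0$.

Since $\rho$ has degree zero, its centralizer in $A$ is $A_0^{\mathfrak e}\ltimes\exp\mathfrak n^{\mathfrak e}$. Elements of $A_0^{\mathfrak e}$ act trivially on $\mathcal O$. By the description of $A_0$ in §3.1, they form the constant group $GL_n$ in type $W$, and the group of scalings $\lambda^\varepsilon$ otherwise.

Write $\rho(a)\sigma=-\chi(a)\sigma$. The character $\chi$ determines $\sigma_0$ up to a scalar, and we fix that scalar. The other components $\sigma_j$, for even $j\ge2$, are arbitrary closed elements of
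$$\Omega^m_\chi\otimes\textstyle\bigwedge^j(\xi),\qquad\Omega^{m-j}_{\chi+j\psi},\qquad e^{(c-j)x_0}\bigl(\Omega_\chi^{m+1-j}\oplus dx_0\wedge\Omega_\chi^{m-j}\bigr)$$
in types $W$, $HO$, $KO$ respectively.

Lemma 5 remains true with $\mathfrak n^{\mathfrak e}$ in place of $\mathfrak n$, if exactness is taken in these semi-invariant complexes. Indeed, contraction with an invariant element preserves semi-invariance. Also, $f\mapsto\iota_f\sigma_0$ matches invariant $f$ with semi-invariant primitives. In type $W$, take $p$ constant and $Y$ invariant in the proof of (ii).

The $\exp\mathfrak n^{\mathfrak e}$-orbits are therefore the cohomology classes of the components $\sigma_j$.

* In type $W$, only $j=n$ contributes, and only if $n\ge2$ is even. It gives $\mathrm H^m_\chi$, on which $GL_n$ acts through all nonzero scalars.
* In type $HO$, we obtain $\bigoplus_j\mathrm H^{m-j}_{\chi+j\psi}$. Scaling acts on the $j$th summand by $\lambda^j$.
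* In type $KO$, the homotopy $\iota_{\partial_0}$ kills the cohomology unless $j=c$. For $j=c$ we obtain $\mathrm H^{m+1-c}_\chi\oplus\mathrm H^{m-c}_\chi$, on which scaling acts by $\lambda^c$.

Finally, by Lemma 5 and the Poincaré lemma, the normal form of $\sigma$ in §3.1 is $\nu$ when the $\mathrm H^0$-component vanishes. Otherwise it is $\nu+1$ or $\nu+dx_0$. This proves cases 8–10 and completes the proof of Theorem D. ∎
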